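\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\dist}{\mathop{\rm dist}}
\newcommand{\ve}{\varepsilon}
\begin{document}
\title{Exponentially Small Regularity Exponents for Fully Nonlinear Elliptic Equations from the Cartan Cubic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We deform the Cartan isoparametric cubic to obtain solutions of fully nonlinear uniformly elliptic equations whose gradients have a H\"older exponent that is exponentially small in a power of the ellipticity ratio.

The equations in question are
\begin{equation}F(D^2u)=0\tag{1.1}\end{equation}
in a domain of $\R^n$, where the function $F$ on symmetric matrices satisfies
\begin{equation}\tr N\le F(M+N)-F(M)\le\Lambda\tr N\qquad\hbox{for }N\ge0 .\tag{1.2}\end{equation}
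We call $\Lambda$ the {\em ellipticity ratio}, and understand solutions in the viscosity sense [CC]. A basic example is the Isaacs operator
\begin{equation}F(M)=\sup_b\inf_a\tr(A_{ab}M),\qquad I\le A_{ab}\le\Lambda I.\tag{1.3}\end{equation}

Let $\alpha(n,\Lambda)$ be the supremum of those $\alpha\le1$ for which all solutions of all equations (1.1), (1.2) are locally $C^{1,\alpha}$. Difference quotients of a solution obey the Krylov--Safonov estimate, so this number is positive [CC, Corollary 5.7]. Mooney's quantitative form of that estimate [Mo, Section 2] gives
\begin{equation}\alpha(n,\Lambda)\ge\exp(-C_n\Lambda^{n-1}).\tag{1.4}\end{equation}

Upper bounds require singular solutions, and there are none if $n=2$ or if $F$ is convex. Nadirashvili and Vl\u adu\c t [NV1] found the first non-classical solution, in dimension 12. Nadirashvili, Tkachev and Vl\u adu\c t [NTV] reached dimension 5 with the function $P_5/|x|$, where $P_5$ is the Cartan cubic [Ca], and raised the question of the optimality of $C^{1,\alpha}$-regularity in low dimensions. It was then shown in [NV3] that $P_5/|x|^{2-\alpha}$ is a solution for each $\alpha\in(0,1]$. Proposition 3.1 of that paper gives an ellipticity ratio $O(\alpha^{-2})$, whence
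$$\alpha(n,\Lambda)\le C\Lambda^{-1/2},\qquad n\ge5 .$$
More recently, Chu [Ch] obtained non-classical solutions from other Jordan algebras, and Kim [K] found singular solutions in dimension 4.

As far as we know, all previous upper bounds for $\alpha(n,\Lambda)$ decay at most like a power of $\Lambda$. The exponential in (1.4) could thus have been an artifact of the proof, which treats each derivative of $u$ separately as a solution of an arbitrary linear equation with measurable coefficients. We prove that it is not.

\medskip
{\bf Theorem 1.1.} {\it There are absolute constants $\theta>0$ and $\Lambda_0$ with the following property. For every $\Lambda\ge\Lambda_0$ there is a non-zero odd function $u$ on $\R^5$, smooth away from the origin and homogeneous of order $1+\alpha$, with
$$0<\alpha\le\exp(-\Lambda^{\theta}),$$
which is a viscosity solution in $\R^5$ of an Isaacs equation $(1.1)$, $(1.3)$.}

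\medskip
Together with (1.4), this determines the type of decay of the optimal exponent.

\medskip
{\bf Corollary 1.1.} {\it For $n\ge5$ and $\Lambda\ge\Lambda_0$,
$$\exp(-C_n\Lambda^{n-1})\le\alpha(n,\Lambda)\le\exp(-\Lambda^\theta).$$
In particular, $\log\log(1/\alpha(n,\Lambda))$ is comparable to $\log\Lambda$, and no power of $\Lambda$ bounds $\alpha(n,\Lambda)$ from below.}

\medskip
Smoothness of the operator does not improve the a priori estimate.

\medskip
{\bf Corollary 1.2.} {\it Let $n\ge5$, $\Lambda\ge\Lambda_0$ and $\exp(-\Lambda^\theta)<\alpha'\le1$. There is no constant $C$ such that $\|u\|_{C^{1,\alpha'}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}$ for all solutions in $B_1$ of all equations $(1.1)$, $(1.2)$ with $F\in C^\infty$ and $F(0)=0$.}

\medskip
The idea is as follows. The gradient of $P_5/|x|^2$ takes values in a convex body whose extreme points form a Veronese surface. We deform the function, keeping it homogeneous of order one, so that its directional derivatives have local maxima only where its Hessian is exponentially small. Geometrically, the Veronese surface grows finitely many sharp horns. An exponentially small increase of the order of homogeneity then removes these maxima. Throughout the deformation the Hessian has signature $(2,2)$ or $(1,1)$, which is what lets us compare Hessians at distant points.

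The horns are suggested by the hyperbolic hedgehogs of Martinez-Maure [MM] and Panina [P], and the last step by Safonov's linear example [S]. The passage from a hyperbolic family of Hessians to an equation is the method of [NV1], [NV2]. For linear equations in divergence form, an exponentially small H\"older exponent was recently obtained by Guerra [G].

\medskip
{\em Remark 1.1.} The last part of the proof is by contradiction, and we do not obtain a value of $\theta$. The operator in Theorem 1.1 is not claimed to be orthogonally invariant.

\medskip
Section 2 contains the criterion for being a solution and two algebraic tools. In Section 3 we deform the Cartan cubic. Section 4 establishes the hyperbolicity of the resulting family of matrices and deduces the results above.

\section{Preliminary results}

Symmetric matrices are identified with quadratic forms, and $\|\cdot\|$ is the operator norm. We first give a quantitative version of the criterion of [NV2].

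\medskip
{\bf Lemma 2.1.} {\it Let $u\ne0$ be odd, homogeneous of order $1+\alpha\in(1,2)$ and smooth in $\R^n\setminus\{0\}$. Suppose that, for some $\mu\in(0,1]$, every difference $D=D^2u(x)-D^2u(x')$ satisfies $\lambda_{\max}(D)\ge\mu\|D\|$. Then $u$ is a viscosity solution in $\R^n$ of an equation $(1.1)$, $(1.3)$ with $\Lambda=n/\mu$.}

\medskip
{\em Proof.} Let $\mathcal A=\{A:I\le A\le\Lambda I\}$. For each difference $D$,
$$\max_{A\in\mathcal A}\tr AD\ge\Lambda\lambda_{\max}(D)-(n-1)\|D\|\ge0 .$$
The set $\mathcal M$ of Hessians of $u$ is a cone. Hence $\max_{\mathcal A}\tr A(lM-(1-l)M')\ge0$ for $M,M'\in\mathcal M$ and $l\in[0,1]$. By the minimax theorem, some $A\in\mathcal A$ satisfies $\tr AM\ge0\ge\tr AM'$. Therefore
$$F(X)=\sup_{M\in\mathcal M}\ \inf\{\tr AX:\ A\in\mathcal A,\ \tr AM\ge0\}$$
vanishes on $\mathcal M$. No $C^2$ function touches $u$ from above or below at the origin, since $Du(0)=0$ and $u/|x|^2$ is unbounded in both directions there. \hfill$\square$

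\medskip
{\bf Lemma 2.2.} {\it Let $M,M'$ be quadratic forms over an ordered field, each having as many positive as negative squares. If $M-M'$ is semidefinite, then $M$ and $M'$ have the same signature and the same kernel.}

\medskip
{\em Proof.} Say $M\ge M'$, with signatures $(k,k)$ and $(k',k')$. The positive indices give $k\ge k'$ and the negative ones give $k\le k'$. Let $M$ be negative definite on a $k$-dimensional subspace $W$, and let $0\ne z\in\ker M$. On the span of $W$ and $z$ we have $M'\le M\le0$, and $M'$ cannot be negative definite there. A non-zero vector of this span on which $M'$ vanishes is also a zero of $M$, so it is a multiple of $z$. Thus $(M-M')(z,z)=0$, and semidefiniteness gives $M'z=Mz=0$. The two kernels have the same dimension, so they coincide. \hfill$\square$

\medskip
We apply this lemma over Robinson's field of asymptotic numbers [LR], which keeps track of polynomial bounds. Let $K=K_j\to\infty$ and fix a free ultrafilter on the indices $j$. Statements about sequences are meant to hold on a set of indices in the ultrafilter. A sequence $z$ is {\em moderate} if $|z|\le K^C$ for some $C$, and {\em negligible} if $|z|\le K^{-C}$ for every $C$. We write $z\approx z'$ if $z-z'$ is negligible.

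A real sequence which is not negligible satisfies $z\ge K^{-C}$ or $z\le-K^{-C}$ for some $C$. So moderate sequences modulo negligible ones form an ordered field $\KK$. A moderate sequence of symmetric matrices defines a form over $\KK$. This form is indefinite exactly when $\lambda_{\max}\ge K^{-C}$ and $\lambda_{\min}\le-K^{-C}$ for some $C$.

\section{The Cartan cubic and its deformation}

We realize $\R^5$ as the space $V$ of traceless symmetric $3\times3$ matrices, with $|x|^2=\tr x^2$. The Cartan cubic is then a multiple of $\det x$. Put
$$g_0(x)=-2\det x/|x|^2 .$$

{\bf Lemma 3.1.} {\it If $|x|=1$ and $x_1\ge x_2\ge x_3$ are the eigenvalues of $x$, then the eigenvalues of $D^2g_0(x)$ are $4x_1^3,\ 4x_2^3,\ 4x_3^3,\ -8g_0(x),\ 0$.}

\medskip
{\em Proof.} Take $x$ diagonal. On the plane of diagonal matrices, $g_0$ is a multiple of $|x|\cos3\vartheta$ in polar coordinates. This gives the last two eigenvalues. If $\{i,j,k\}=\{1,2,3\}$, the off-diagonal direction $(i,j)$ is an eigenvector with eigenvalue
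$$\frac{\partial_ig_0-\partial_jg_0}{x_i-x_j}=2x_k+4x_1x_2x_3=2x_k(1+2x_ix_j)=4x_k^3 .\eqno\square$$

For a unit vector $e\in\R^3$ put
$$s=\langle xe,e\rangle,\qquad h=xe-se .$$
Let $w$ be the traceless part of the restriction of the form $x$ to $e^\perp$, let $\pm\rho$ be its eigenvalues, $\rho\ge0$, and let $t=s/\rho$. For fixed $e$, the quantities $(s,h,w)$ are linear coordinates on $V$, and $(\rho,\varphi)$ will denote polar coordinates in the $w$-plane. For fixed $x$, they are tensor fields on the projective plane of directions $\pm e$. We write $D$ for differentiation in $x$ and $\nabla$ for covariant differentiation in $e$. Direct differentiation gives
\begin{equation}
\nabla s=2h,\quad\nabla^2s=2w-3sI,\quad\nabla w=O(|h|),\quad|x|^2=\tfrac32s^2+2|h|^2+2\rho^2 .\tag{3.1}
\end{equation}
Let $e_0(x)$ be an eigenvector for $x_2$, and put $t_0(x)=t(x,e_0(x))\in[-\frac23,\frac23]$. At $e=e_0(x)$ we have $h=0$, $s=x_2$ and
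\begin{equation}g_0=s-\rho\,\frac{t^3}{1+3t^2/4}.\tag{3.2}\end{equation}
In particular $g_0$ lies between $2x_2/3$ and $x_2$. Thus $g_0(x)$ is a critical value of the right side of (3.2), viewed as a function of $e$. It is this function that we deform.

\medskip
{\em Parameters.} Let $K$ be large, and put
$$\gamma=K^{-1},\qquad\tau=K^{-3},\qquad\delta=K^{-k_0},\qquad\ve_0=\exp(-K).$$
We also use absolute constants $\sigma$ (small), $C_0=10/\sigma$, $\kappa$ (large) and $k_0\ge8$ (large), chosen in this order. In this section the positive constants $c,C$, and those implicit in $O(\cdot)$, depend on neither $K$ nor $k_0$. The symbol $K^*$ denotes a power of $K$ whose exponent may depend on $k_0$ but not on $K$. We write $A\asymp B$ if both $A/B$ and $B/A$ are at most $K^*$.

\medskip
{\em Functions of $t$.} Fix a smooth odd function $\psi(z)$ that vanishes on $[0,1]$, equals $\exp(-1/(z-1))$ just to the right of $1$, equals $z^3$ for $z\ge4$, and has $\psi''>0$ for $z>1$. It exists because the tangent to $z^3$ at $4$ meets the axis at $8/3>1$. Put
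$$\Psi(t)=\frac{\tau^3\psi(t/\tau)}{1+3t^2/4},\qquad\ve(t)=\ve_0+|\Psi(t)| .$$
Since $\psi''\ge c(\psi'+\psi)$ on $[1,7]$, for $\tau\le t\le7\tau$ and $k\le5$ we have
\begin{equation}
\Psi''\ge\Psi'\ge\Psi\ge0,\qquad t\Psi'-\Psi\ge\tau\Psi',\qquad|\Psi^{(k)}|\le C\tau^{3-k},\tag{3.3}
\end{equation}
\begin{equation}|\Psi^{(k)}|\le K^C(\Psi+\ve_0^2)\le K^C\ve(t).\tag{3.4}\end{equation}
For (3.4), consider separately $t/\tau-1\ge1/(2K)$ and $t/\tau-1\le1/(2K)$. Let $\chi(t)\in[0,1]$ be a fixed smooth even function of $t/\tau$, equal to $1$ for $|t|\le2\tau$ and to $0$ for $|t|\ge3\tau$.

\medskip
{\em Functions of $e$.} Choose a maximal $4\delta$-separated set $\{e_i\}$ in the projective plane. For a parameter $\ve\in[\ve_0,\tau^2]$ put
$$r_i=\dist(e,e_i)/\delta,\qquad R_i=\sqrt{r_i^2+\ve^2},\qquad U(R)=\kappa\exp(-C_0R^{1-\gamma}).$$
Let $v(e,\ve)$ be the regularized maximum of the boundedly many numbers $U(R_i)$ with $r_i<7$. Here the regularized maximum is the convolution of $\max$ with a product of even mollifiers of a small fixed width. It is smooth, convex and non-decreasing, and its partial derivatives sum to $1$. As $\min r_i\le4$, the terms with $r_i\ge6$ have no effect, so $v$ is smooth. On the disc $\{r_i\le1\}$ all other $r_l$ are at least $3$, so $v=U(R_i)$ there.

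On such a disc we drop the index $i$. Fix a smooth cutoff $\zeta(r)\in[0,1]$, equal to $1$ for $r\le1/2$ and supported in $r<1$. Put
$$\beta=R^{1+\gamma}-\ve^{1+\gamma},\qquad b=\sigma\zeta\beta\;\partial_r\otimes\partial_r,\qquad a=1-\zeta+\zeta R,$$
where $\partial_r$ is the unit radial field. Outside the discs put $b=0$ and $a=1$. Note that $\ve\le a\le2$, that $a=R$ for $r\le1/2$, and that $a\ge1/2$ elsewhere.

If $\delta Y$ are normal coordinates at $e_i$, then $\beta\,\partial_r\otimes\partial_r=(\beta/r^2)\,Y\otimes Y$ is smooth. Near $e_i$, each of $v,b,a$ is built from functions of $(Y,\ve)$ that are homogeneous of order $1$ or $1\pm\gamma$. The choice $\gamma=1/K$ ensures that $1/3\le R^{\gamma}\le3$ on $[\ve_0,8]$. Consequently each $f\in\{v,b,a\}$ is bounded, and for derivatives of order at most five,
\begin{equation}
|(\delta\nabla)^kf|\le Ca^{1-k}\quad(k\ge1),\qquad|(\delta\nabla)^k(\ve\partial_\ve)^lf|\le C\ve a^{-k}\quad(l\ge1).\tag{3.5}
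\end{equation}

The deformation of (3.2), defined for $|t|\le7\tau$, is
\begin{equation}
H(x,e)=s-\rho\Psi(t)+\delta^2\chi(t)\Big(sv+\tr(wb)-a\frac{s^3}{\rho^2}\Big),\qquad\ve=\ve(t).\tag{3.6}
\end{equation}
It is odd and homogeneous of order one in $x$. For $|t|\le\tau$ it reduces to
\begin{equation}
H=P-\delta^2a\frac{s^3}{\rho^2},\qquad P(x,e)=s+\delta^2\big(sv+\tr(wb)\big),\qquad\ve=\ve_0 .\tag{3.7}
\end{equation}
The function $P$ is linear in $x$ and defined everywhere. In statements about $P$ we always take $\chi=1$ and $\ve=\ve_0$.

\medskip
{\bf Lemma 3.2.} {\it {\rm(i)} Let $|x|=1$, $|t|\le7\tau$, $|h|\le\tau$, and put $Z=1+\chi/a$. Then the two eigenvalues of $\nabla^2H$ have opposite signs, and their moduli lie between $c\gamma^2Z$ and $CZ$. The same holds for $\nabla^2P$.

{\rm(ii)} If $a(e,\ve_0)\ge K^3\ve_0$, there is a positive definite $A$ of trace one such that}
$$\tr\big(A\nabla^2P(x,e)\big)\ge(1+\gamma/a)\,s-C\delta|x|\qquad\hbox{\it whenever }s=s(x,e)\ge0 .$$

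{\em Proof.} (i) Here $\rho\ge1/2$. By (3.1) and (3.3), $\nabla^2(s-\rho\Psi)=2w+O(\tau)$.

Consider the Hessian of the last term of (3.6). The terms in which some derivative falls on $s,w,\rho$ or $t$ are $O(\delta K^C)$ by (3.4) and (3.5), hence $O(\tau)$ for $k_0$ large. In the remaining terms these four quantities are frozen. Then $sv$ and $as^3/\rho^2$ contribute $O(\tau\chi/a)$.

There remain $2w$ and the term with $b$. Up to curvature corrections $O(\delta^2)$, their sum is the Euclidean Hessian in $Y$ of $B(r)\,w(\partial_r,\partial_r)$, where $B=r^2+\sigma\chi\zeta\beta$ and $w$ is constant. In the polar frame, with $w(\partial_r,\partial_r)=\rho\cos\varphi$, this Hessian is $\rho Q$, where
$$Q=\begin{pmatrix}p\cos\varphi&-m\sin\varphi\\-m\sin\varphi&-q\cos\varphi\end{pmatrix},\qquad p=B'',\quad q=\frac{4B}{r^2}-\frac{B'}r,\quad m=2\Big(\frac Br\Big)' .$$
The term $r^2$ contributes $2$ to each of $p,q,m$. For $\beta$ we have
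$$\frac{\beta'}r=(1+\gamma)R^{\gamma-1},\qquad\beta''=(1+\gamma)R^{\gamma-1}\frac{\gamma r^2+\ve^2}{R^2},\qquad\frac{1+\gamma}2\le\frac{\beta}{r^2R^{\gamma-1}}\le1 .$$
The last inequalities follow from the concavity of $z^{(1+\gamma)/2}$ on $[0,R^2]$. Hence $c\gamma Z\le p,q,m\le CZ$ for $r\le1/2$. For $r\ge1/2$ we have $p,q,m\in[1,3]$, provided $\sigma$ is small. Outside the discs $p=q=m=2$.

In all cases $\|Q\|\le CZ$ and
$$\det Q=-pq\cos^2\varphi-m^2\sin^2\varphi\le-c\gamma^2Z^2 .$$
Since $\nabla^2H=\rho Q+O(\tau Z)$ and $\tau=\gamma^3$, the claim for $H$ follows. The same calculation gives, for every $x$,
\begin{equation}\nabla^2P=\rho Q+s(\delta^2\nabla^2v-3I)+O(\delta|x|),\tag{3.8}\end{equation}
and with it the claim for $P$.

(ii) Take $A={\rm diag}(q,p)/(p+q)$, so that $\tr AQ=0$. By (3.8) it suffices to prove
\begin{equation}\tr(A\,\delta^2\nabla^2v)\ge4+\gamma/a .\tag{3.9}\end{equation}
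For $R\le8$ we have $U'\le-c\kappa$, with $c$ independent of $\kappa$, and
$$U''=|U'|\big(\gamma/R+C_0(1-\gamma)R^{-\gamma}\big).$$
Since $\ve/R\le K^{-3}$, the radial and angular eigenvalues of $\delta^2\nabla^2U(R)$ satisfy
$$U_{\rm rad}\ge|U'|\,(0.9\gamma/R+C_0/2),\qquad U_{\rm ang}\ge-|U'|/R .$$

If $r\le1/2$, then $\beta/r^2\ge(1-\ve/R)R^{\gamma-1}$. This gives $q\ge2.5\sigma R^{\gamma-1}$, while $p\le2+1.1\sigma\gamma R^{\gamma-1}$. Using $\sigma C_0=10$ and $R^\gamma\ge1/3$, we get
$$qU_{\rm rad}+pU_{\rm ang}\ge|U'|\Big(\frac{\sigma\gamma}{3R^2}+\frac2R\Big).$$
As $p+q\le C/R$, this yields (3.9) for large $\kappa$.

If $1/2\le r\le1$, then $qU_{\rm rad}+pU_{\rm ang}\ge(C_0/2-6)|U'|\ge c\kappa$. Outside the discs, $A=I/2$ and $\delta^2\Delta U(R_i)\ge c\kappa$ for each $i$ with $r_i<7$. The regularized maximum inherits this bound. So (3.9) holds everywhere for large $\kappa$. \hfill$\square$

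\medskip
If $\chi<1$, then $a\ge\ve\ge c\tau^3$. Thus $Z\asymp1/a$ in all cases.

\medskip
{\em The function $g$.} Call the cone $\{|t_0|\le6\tau\}$ the {\em strip}. For a unit $x$ in the strip, let $\mathcal D(x)$ be the disc of radius $\sqrt\delta$ about $e_0(x)$. By (3.1), on this disc $|h|$ is comparable to $\dist(e,e_0)$ and $|t-t_0|\le C\delta$, so Lemma 3.2(i) applies. Moreover,
$$\nabla H=2h+O(\tau^2|h|+\delta).$$
Hence $\nabla H$ has the same winding number along $\partial\mathcal D(x)$ as $\nabla s$, namely $-1$. Each of its zeros has index $-1$. So $H(x,\cdot)$ has exactly one critical point $e(x)$ in $\mathcal D(x)$. It depends smoothly on $x$ and lies within $C\delta$ of $e_0(x)$. In the same way, $P(x,\cdot)$ has exactly one critical point $e^P(x)$ in $\mathcal D(x)$. We extend $e$ and $e^P$ to be constant on rays, and define
$$g(x)=H(x,e(x))\ \hbox{ in the strip},\qquad g(x)=g_0(x)\ \hbox{ elsewhere}.$$
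If $5\tau\le|t_0|\le6\tau$, then $H$ equals the right side of (3.2) on $\mathcal D(x)$, so $e(x)=e_0(x)$ and $g=g_0$. Thus $g$ is smooth on $V\setminus\{0\}$, odd, and homogeneous of order one.

In the strip we write $t(x)$ and $a(x)$ for the values of $t$ and $a$ at $(x,e(x))$. Elsewhere we put $t(x)=t_0(x)$ and $a(x)=1$.

\medskip
{\bf Lemma 3.3.} {\it On the unit sphere, $|D^kg|\le K^*a(x)$ for $2\le k\le4$. At unit vectors of the strip, $|D^ke|\le K^*a(x)$ for $1\le k\le4$, and $|De^P|\le K^*a(e^P,\ve_0)$.}

\medskip
{\em Proof.} Fix a unit $x_*$ in the strip, put $a_*=a(x_*)$, and use the exponential map of the projective plane to define
\begin{equation}G(x,\eta)=a_*^{-1}H\big(x,\exp_{e(x_*)}(\delta a_*\eta)\big).\tag{3.10}\end{equation}
At $(x_*,0)$, all derivatives of $G$ of orders $2$ to $5$ are at most $K^*$. For those involving $\eta$, this follows from (3.4) and (3.5). For those in $x$ alone, note that $s+\delta^2\chi(sv+\tr wb)$ is linear in $x$ as long as $\ve$ and $\chi$ are not differentiated. Each other term is at most $K^C\ve$ or $K^Ca$, or contains a derivative of $\chi$, in which case $a\ge c\tau^3$.

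By Lemma 3.2(i), $G_{\eta\eta}=\delta^2a_*\nabla^2H$ has inverse of norm at most $K^*$. Differentiating $G_\eta(x,\eta(x))=0$ and $Dg=a_*G_x(x,\eta(x))$ gives the bounds. The proof for $P$ is the same, and outside the strip the claim is trivial. \hfill$\square$

\medskip
Differentiating $g=H(x,e(x))$ twice gives
\begin{equation}
D^2g=\Phi+\Theta,\qquad\Phi=D^2H,\qquad\Theta=-(\nabla^2H)^{-1}(\omega,\omega),\qquad\omega=D\nabla H,\tag{3.11}
\end{equation}
where the derivatives of $H$ are partial derivatives at $(x,e(x))$. Here $\omega$ is a pair of linear forms on $V$. Below, $dt$ and $d\varphi$ are also differentials in $x$ at fixed $e$.

\medskip
{\bf Lemma 3.4.} {\it Let $x$ be a unit vector in the strip.

{\rm(i)} The map $(dt,d\varphi,\omega):V\to\R^4$ has kernel $\R x$. It has norm at most $K^*$, and a right inverse of norm at most $K^*$. On the plane $\{s=0,\ w=0\}$ we have $\omega=2h+O(\tau^2|h|)$.

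{\rm(ii)} $\Phi$ is a quadratic form in $dt$ and $d\varphi$. If $|t|\le\tau$, then
$$\Phi=\delta^2a\rho\,(-6t\,dt^2+2t^3d\varphi^2).$$
If $|t|\ge\tau$, its matrix in these variables has eigenvalues of opposite signs and of moduli $\asymp a$.}

\medskip
{\em Proof.} (i) All four forms vanish on $x$ by homogeneity, and they are bounded by $K^*$. Regard $H$ as a function of $(e,s,w)$. A variation of $x$ in the plane $\{s=0,\ w=0\}$ changes $\nabla H$ only through $\nabla s$ and $\nabla w$. Since $H_s=1+O(\tau^2)$ and $H_w=O(\tau^2)$, (3.1) gives the formula for $\omega$. The forms $dt,d\varphi$ vanish on this plane and are uniformly independent on $\{h=0\}$. This proves (i).

(ii) For fixed $e$, $H$ is a function of $(s,w)$ that is homogeneous of order one. Its Hessian is therefore a form in $dt,d\varphi$. For any function $f(t)$,
$$D^2(\rho f)=\rho f''dt^2+\rho(f-tf')\,d\varphi^2 .$$
With (3.7), this settles the case $|t|\le\tau$. By oddness it remains to consider $t\ge\tau$. Freezing $\ve$ and $\chi$ in (3.6) gives the form
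$$-\rho\,(\Psi''+6\delta^2\chi at)\,dt^2+\rho\,(t\Psi'-\Psi+2\delta^2\chi at^3)\,d\varphi^2 .$$
By (3.3), both brackets are at least $E=\tau\Psi+\delta^2\tau^3\chi a$.

The omitted terms contain a derivative of $\ve$ or $\chi$. Recall that $\Psi\ge c\tau^3$ wherever $\chi\ne1$. So by (3.4) and (3.5) these terms are $O(\delta^2K^C(\Psi+\ve_0^2))$. For large $k_0$ this is $o(E)$: use $a\ge\ve_0$ if $\chi=1$, and $\Psi\ge c\tau^3$ otherwise. The same two cases give $E\ge a/K^*$. The upper bound follows from (3.4). \hfill$\square$

\medskip
In particular, $\|D^2g(x)\|\asymp a(x)$ on the unit sphere. By Lemma 3.3,
\begin{equation}\log\|D^2g\|\ \hbox{ is $K^*$-Lipschitz on the unit sphere.}\tag{3.12}\end{equation}

Finally we raise the order of homogeneity. In the strip put $\nu(x)=\rho(x,e(x))$. Near the boundary of the strip, $\nu=(x_1-x_3)/2$. Continue $\nu$ by this formula up to $|t_0|=1/3$, and then interpolate with $|x|$ by a fixed cutoff in $t_0$, so that $\nu=|x|$ for $|t_0|\ge1/2$. The function $\nu$ is positive, even, smooth and homogeneous of order one. For $L\ge1$ define
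$$\alpha=\ve_0/L,\qquad u=\nu^\alpha g .$$
By Lemma 3.3, on the unit sphere
\begin{equation}|D^k(u-g)|\le K^*\alpha\le K^*a(x)/L,\qquad k\le4 .\tag{3.13}\end{equation}

\section{Proofs}

In view of Lemma 2.1, what remains is a hyperbolicity estimate that is polynomial in $K$.

\medskip
{\bf Proposition 4.1.} {\it There is an integer $j\ge1$ such that, for $L=K^j$ and all sufficiently large $K$, every difference $D=D^2u(x)-D^2u(x')$ with $x,x'\ne0$ satisfies}
$$\min\{\lambda_{\max}(D),-\lambda_{\min}(D)\}\ge L^{-2}\|D\| .$$

{\em Proof.} Suppose not. For each $j$ choose a large $K_j\ge\exp j$ and a pair $x,x'$ for which the inequality fails. We work over the field $\KK$ of Section 2. The quantities $K^*$ are moderate. The quantities $1/L$ and $\ve_0L$ are negligible, the latter because $L\le\exp(\log^2K)$. By assumption, $D/\|D\|$ is semidefinite over $\KK$.

We first restate the results of Section 3 over $\KK$.

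\medskip
{\bf Lemma 4.1.} {\it Let $x$ be a sequence of unit vectors, and let $a=a(x)$ and $M=D^2g(x)/a$.

{\rm(i)} If $t(x)\not\approx0$, then $M$ has signature $(2,2)$ and kernel $\KK x$.

{\rm(ii)} Let $t(x)\approx0$. Put $e=e(x)$, $\omega_e=\nabla P(\cdot,e)$ and $J(z)=a\nabla^2P(z,e)$. Then over $\KK$
$$M=-J(x)^{-1}(\omega_e,\omega_e).$$
This form has signature $(1,1)$ and kernel $\ker\omega_e$.

{\rm(iii)} In case {\rm(ii)}, let $z\in\ker\omega_e$ be non-zero over $\KK$. If $s(z,e)=0$, then $\det J(z)<0$. If $s(z,e)>0$ and $a\ge K^3\ve_0$, then $J(z)$ takes a positive value.}

\medskip
{\em Proof of Lemma 4.1.} Part (i) follows from Lemma 3.1 outside the strip, and from (3.11) and Lemmas 3.2(i) and 3.4 inside it.

If $t\approx0$, the cubic term of (3.7) contributes negligibly to $\Phi/a$, $\omega$ and $a\nabla^2H$. This gives (ii).

For (iii), normalize $|z|=1$. Since
\begin{equation}\omega_e=2h(\cdot,e)+O(\delta),\tag{4.1}\end{equation}
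we have $|h(z,e)|\le C\delta$. If $|s|\le\tau\rho$ at $(z,e)$, apply Lemma 3.2(i) to $P$. If $s>\tau\rho$, then $s\ge c\tau$, and Lemma 3.2(ii) gives $\tr AJ(z)\ge c\gamma\tau$. \hfill$\square$

\medskip
{\em Step 1: the two points are negligibly close.} By symmetry and homogeneity we may assume that $|x|=1$ and $a:=a(x)\ge a(x')|x'|^{\alpha-1}$. Put
$$\hat x=x'/|x'|,\qquad y=|x'|^{1-\alpha}\hat x,\qquad M=D^2g(x)/a,\qquad M'=D^2g(y)/a .$$
Both forms are moderate, and $D/a\approx M-M'$ by (3.13). So $M-M'$ is semidefinite over $\KK$. As $M$ is indefinite, $M'\not\approx0$. Thus $M'$ equals $D^2g(\hat x)/a(x')$ times the positive element $a(x')/(a|y|)$ of $\KK$. By Lemmas 4.1 and 2.2, $M$ and $M'$ have the same signature and the same kernel. We claim that $y\approx x$.

Suppose the signature is $(2,2)$. Then $\hat x\approx\pm x$. By (3.12), Lemma 3.3 and oddness, $M'=\pm M/|y|$ over $\KK$. The form $(1\mp1/|y|)M$ is semidefinite only if $y\approx x$.

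Suppose the signature is $(1,1)$. Put $e=e(x)$ and $e'=e(x')$, so that $\ker\omega_e=\ker\omega_{e'}$ over $\KK$. By (4.1), $h(z,e)=0$ implies $|h(z,e')|\le C\delta|z|$. Write $e'=e\cos\vartheta+f_1\sin\vartheta$ with $e,f_1,f_2$ orthonormal, and take $z=f_1\otimes f_2+f_2\otimes f_1$. We get $|\sin\vartheta|\le C\delta$. Hence both $e$ and $e'$ lie within $C\delta$ of $e_0(\hat x)$.

Now $\omega_e(\hat x)\approx0\approx\omega_{e'}(\hat x)$, and both maps have bounded right inverses. So there are $z,z'\approx\hat x$ with $\nabla P(z,e)=0$ and $\nabla P(z',e')=0$ exactly. By uniqueness of the critical point, $e=e^P(z)$ and $e'=e^P(z')$. By Lemma 3.3 and (3.5), $\log a(e^P,\ve_0)$ is $K^*$-Lipschitz. Using Lemma 3.3 again, we obtain
$$a(x')/a\approx1,\qquad\dist(e,e')/a\approx0 .$$
It follows that $|y|$ and $1/|y|$ are moderate. By (3.5) we may replace $e'$ by $e$ in the formula of Lemma 4.1(ii), so that $M'=-J(y)^{-1}(\omega_e,\omega_e)$.

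The $2\times2$ matrices $J(x),J(y)$ have negative determinants, and $J(x)^{-1}-J(y)^{-1}$ is semidefinite. Therefore
$$\det J(x-y)=\det J(x)\,\det J(y)\,\det\big(J(x)^{-1}-J(y)^{-1}\big)\ge0 .$$
But $x-y\in\ker\omega_e$ and $s(x-y,e)\approx0$. Lemma 4.1(iii) gives $y\approx x$.

In both cases we conclude that $x'\approx x$.

\medskip
{\em Step 2: the Hessian at $x$ is exponentially small.} Put $d=|x-x'|$ and $\xi=(x-x')/d$. By Taylor's formula, Lemma 3.3, (3.12) and (3.13),
$$D/(ad)\approx T:=\partial_\xi D^2g(x)/a .$$
So $T$ is semidefinite over $\KK$. Differentiating $D^2g(x)\,x=0$ gives $Tx=-M\xi$, whence $T(x,x)=0$. Semidefiniteness forces $Tx=0$, that is, $\xi\in\ker M$.

If $t(x)\not\approx0$, then $\xi\approx\pm x$ and $T=\mp M$ is indefinite. Hence $t(x)\approx0$ and $\xi\in\ker\omega_e$.

We compute $T$ from the function $G$ of (3.10) with $x_*=x$. The third derivative of the critical value $G(x,\eta(x))$ is the third derivative of $G$ evaluated on the lifts $(z,D\eta\,z)$. Over $\KK$ we have $\delta D\eta=-\mathcal E$, where $\mathcal E=J(x)^{-1}\omega_e$. In particular the lift of $\xi$ is $(\xi,0)$. In (3.7), $P$ is linear in $x$, and $s\approx0$. It follows that
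$$T(z,z)=J(\xi)(\mathcal Ez,\mathcal Ez)-6\delta^2\rho^{-2}s(\xi,e)\,\ell(z)^2,$$
where $\ell$ is the differential of $s(x,e(x))$. The map $\mathcal E$ is onto, and $\ell=s(\cdot,e)$ on $\ker\mathcal E=\ker\omega_e$.

If $s(\xi,e)\approx0$, then $T$ is indefinite by Lemma 4.1(iii). So, reversing the order of the two points in $D$ and $\xi$ if necessary, we may assume $s(\xi,e)>0$ in $\KK$. Then $T(\xi,\xi)<0$, so $T\le0$. Since $\ell(\xi)\ne0$ and $\mathcal E\xi=0$, the map $\mathcal E$ is still onto on $\ker\ell$. Therefore $J(\xi)\le0$, and Lemma 4.1(iii) gives
$$a<K^3\ve_0 .$$
We have also found that, for some $C$,
\begin{equation}-\lambda_{\min}(D)\ge K^{-C}\ve_0d,\qquad\|D\|\le K^C\ve_0d .\tag{4.2}\end{equation}

\medskip
{\em Step 3: the factor $\nu^\alpha$ supplies a positive direction.} The point $e(x)$ lies within $K^3\ve_0$ of some $e_i$. By Lemma 3.3, on a ball of radius $1/K^*$ about $x$ we have $|t|\le\tau$, and $e(\cdot)-e_i=O(K^*\ve_0)$ in $C^3$. This ball contains $x'$. From now on $s,h,w,\rho$ are taken at the fixed direction $e_i$.

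Put $c_*=1+\delta^2v(e_i,\ve_0)\ge1$, so that $P(\cdot,e_i)=c_*s$. By (3.7) and Lemma 3.3, both $g-c_*s$ and $\nu-\rho$ are $O(K^*\ve_0)$ in $C^3$ on the ball. Hence
$$u=g+c_*\alpha\,s\log\rho+O(K^*\ve_0^2)\quad\hbox{in }C^3 .$$
Since $a(\cdot)=O(K^*\ve_0)$ in $C^1$, replacing $e(\cdot)$ by $e_i$ in the Hessian of $s^3/\rho^2$ changes $\Phi$ by $O(K^*\ve_0^2)$ in $C^1$. Write $[\,\cdot\,]$ for the difference of the values at the two points, in the same order as in $D$. Then (3.11) gives
\begin{equation}
D=[\tilde\Phi]+[\Theta]+O(K^*\ve_0^2d),\qquad\tilde\Phi=c_*\alpha D^2(s\log\rho)-\delta^2a(\cdot)D^2\frac{s^3}{\rho^2}.\tag{4.3}
\end{equation}

The form $\tilde\Phi$ involves only the variables $(s,w)$. Its restriction to the $w$-plane, with the norm $\rho$, has a radial eigenvalue $m_1$ and an angular eigenvalue $m_2$. For a function $f(s,\rho)$ these are $f_{\rho\rho}$ and $f_\rho/\rho$. Since $f_{\rho\rho}+3f_\rho/\rho=0$ for $f=s^3/\rho^2$,
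$$m_1+3m_2=2c_*\alpha\,s/\rho^2 .$$
Let $\vartheta\approx0$ be the angle between $w(x)$ and $w(x')$. Let $z_1,z_2$ be an orthonormal basis of the $w$-plane with $z_1$ bisecting this angle, and put $d_k=[\tilde\Phi](z_k,z_k)$. Then $d_1+d_2=[m_1+m_2]$ and $d_1-d_2=[m_1-m_2]\cos\vartheta$. Consequently
$$\Big(2-\frac1{\cos\vartheta}\Big)d_1+\Big(2+\frac1{\cos\vartheta}\Big)d_2=2c_*\alpha\,[s/\rho^2].$$
As $s(x)\approx0$, we have $[s/\rho^2]/d\approx s(\xi)/\rho^2$, which is positive in $\KK$. So $d_k\ge K^{-C}\alpha d$ for one $k\in\{1,2\}$ and some $C$.

It remains to remove $[\Theta]$. By Lemmas 3.2(i) and 3.4(i), we have exact factorizations $\Theta(x)=a\,\ell_1\ell_2$ and $\Theta(x')=a\,\ell_1'\ell_2'$ into moderate linear forms. Each of the two pairs is independent over $\KK$ on the $h$-plane. After renumbering, $\ell_1$ and $\ell_2'$ are independent there as well. So we can add to $z_k$ a moderate vector of the $h$-plane and obtain $z$ with $\ell_1(z)=\ell_2'(z)=0$ exactly. By (4.3),
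$$D(z,z)=d_k+O(K^*\ve_0^2d\,|z|^2).$$
Since $\ve_0^2/\alpha=\ve_0L$ is negligible, $\lambda_{\max}(D)\ge K^{-C}\ve_0d/L$ for some $C$. Together with (4.2), this gives, for some $C$,
$$\min\{\lambda_{\max}(D),-\lambda_{\min}(D)\}\ge K^{-C}L^{-1}\|D\|\ge L^{-2}\|D\| .$$
This contradicts the choice of $x,x'$, and the proposition follows. \hfill$\square$

\medskip
{\em Proof of Theorem 1.1.} Take $j$ from Proposition 4.1. For large $\Lambda$ put $K=(\Lambda/5)^{1/(2j)}$. Lemma 2.1 with $\mu=K^{-2j}$ shows that $u$ solves an equation (1.1), (1.3) with ratio $\Lambda$. Its order of homogeneity is $1+\alpha$, where
$$\alpha=K^{-j}\exp(-K)\le\exp(-\Lambda^{\theta}),\qquad\theta=1/(3j).\eqno\square$$

{\em Proof of the corollaries.} For $n>5$, regard $u$ as independent of the extra variables, and add the Laplacian in those variables to $F$. As before, no test function touches $u$ on its singular set. The solution is not $C^{1,\alpha'}$ near the origin for any $\alpha'>\alpha$. With (1.4), this proves Corollary 1.1.

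For Corollary 1.2, mollify $F$ and subtract constants. This gives smooth operators $F_k$ that satisfy (1.2), vanish at $0$, and converge uniformly to $F$. By comparison, the solutions of $F_k(D^2u_k)=0$ in $B_1$ with boundary values $u$ converge uniformly to $u$. A uniform $C^{1,\alpha'}$ estimate would pass to the limit, which is impossible. \hfill$\square$

\medskip
{\em Remark 4.1.} Dimension five enters through Lemma 2.2. The Hessian of $g$ always has equally many positive and negative eigenvalues, and its kernel is in general the radial line alone. This is impossible in dimension four. Our argument does not decide whether $\alpha(3,\Lambda)$ and $\alpha(4,\Lambda)$ decay faster than every power of $\Lambda$. Nor does it decide the same question for Hessian equations, or give the exact power of $\Lambda$ in Corollary 1.1.

\bigskip
\centerline{REFERENCES}

\medskip\noindent [CC] L. Caffarelli, X. Cabr\'e, {\it Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., Providence, R.I., 1995.

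\medskip\noindent [Ca] \'E. Cartan, {\it Sur des familles remarquables d'hypersurfaces isoparam\'etriques dans les espaces sph\'eriques}, Math. Z. 45 (1939), 335--367.

\medskip\noindent [Ch] B. Chu, {\it Singular solutions from simple Euclidean Jordan algebras}, arXiv:2611.04378.

\medskip\noindent [G] A. Guerra, {\it On the sharp H\"older exponent in the De Giorgi--Nash--Moser theory}, arXiv:2606.28244.

\medskip\noindent [K] S. Kim, {\it Singular solutions for fully nonlinear elliptic PDE: four dimensions suffice}, arXiv:2612.22467.

\medskip\noindent [LR] A. H. Lightstone, A. Robinson, {\it Nonarchimedean Fields and Asymptotic Expansions}, North-Holland, Amsterdam, 1975.

\medskip\noindent [MM] Y. Martinez-Maure, {\it Contre-exemple \`a une caract\'erisation conjectur\'ee de la sph\`ere}, C. R. Acad. Sci. Paris S\'er. I 332 (2001), 41--44.

\medskip\noindent [Mo] C. Mooney, {\it A proof of the Krylov--Safonov theorem without localization}, arXiv:1811.04914.

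\medskip\noindent [NTV] N. Nadirashvili, V. Tkachev, S. Vl\u adu\c t, {\it Non-classical solution to Hessian equation from Cartan isoparametric cubic}, arXiv:1111.0329.

\medskip\noindent [NV1] N. Nadirashvili, S. Vl\u adu\c t, {\it Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

\medskip\noindent [NV2] N. Nadirashvili, S. Vl\u adu\c t, {\it Octonions and singular solutions of Hessian elliptic equations}, Geom. Funct. Anal. 21 (2011), 483--498.

\medskip\noindent [NV3] N. Nadirashvili, S. Vl\u adu\c t, {\it Singular solutions of Hessian elliptic equations in five dimensions}, arXiv:1211.5812.

\medskip\noindent [P] G. Panina, {\it Planar pseudo-triangulations, spherical pseudo-tilings and hyperbolic virtual polytopes}, arXiv:math/0607171.

\medskip\noindent [S] M. V. Safonov, {\it Unimprovability of estimates of H\"older constants for solutions of linear elliptic equations with measurable coefficients}, Math. USSR Sbornik 60 (1988), 269--281.
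\end{document}
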